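\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exmp}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
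\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{N}

\title[A vanishing theorem for Somekawa K-groups]{A vanishing theorem for Somekawa K-groups of number fields and Beilinson's conjecture on zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beilinson and Bloch conjectured that the Albanese kernel of a smooth projective variety over $\Qb$ vanishes. We prove this for families of Calabi--Yau varieties of every dimension $\geq 3$, for instance for the threefold $w^2=(x^3-x)(y^3-y)(z^3-z)$. To our knowledge, these are the first cases of the conjecture in which the Chow group of zero-cycles over $\C$ is infinite dimensional. The result follows from a theorem on Somekawa K-groups: for an explicit Zariski dense set of pairs of elliptic curves $E,E'$, the group $K(k;E,E',B)$ is torsion for every number field $k$ and every abelian variety $B$ over $k$.
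\end{abstract}

\maketitle

\section{Introduction}
The Somekawa K-group $K(k;A_1,\ldots,A_r)$ of abelian varieties over a field $k$ is generated by symbols $\{a_1,\ldots,a_r\}_{L/k}$, where $L/k$ is finite and $a_i\in A_i(L)$ (\cite{Som}). Much of its interest comes from zero-cycles. By Raskind and Spiess (\cite{RS}), the Albanese kernel of a product of pointed curves is a direct sum of such groups with $r\geq2$. Over number fields the central problem is the following.

\begin{conj}[Beilinson, Bloch; \cite{Bei}, \cite{Blo}]\label{conj}
For a smooth projective variety $X$ over $\Qb$, the Albanese map is injective on the degree zero part of $CH_0(X)$. In particular, $K(k;A_1,\ldots,A_r)$ is torsion when $k$ is a number field and $r\geq2$.
\end{conj}

What is known about these groups depends strongly on the base field.

\begin{exmp}
If $X$ has a nonzero holomorphic form of degree $\geq2$, then $CH_0(X_\C)$ is infinite dimensional (\cite{Mum}, \cite{Roi1}). For such $X$, Conjecture \ref{conj} cannot follow from geometry alone. As far as we know, it has not been proved for any such variety, in any dimension.
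\end{exmp}

\begin{exmp}
Over a $p$-adic field with $p\geq 5$, Gazaki (\cite{Gaz}) determined the image of the Galois symbol on $K(k;A_1,A_2)/n$ by Tate duality, for split semistable reduction. She deduced that the Albanese kernel of the corresponding abelian varieties and products of curves has finite image in $l$-adic cohomology. Galois symbols vanish on divisible elements, so this approach does not reach Conjecture \ref{conj}.
\end{exmp}

\begin{exmp}
Over number fields, Gazaki and Love (\cite{GL1}, \cite{GL2}) used hyperelliptic curves on abelian surfaces to show that many symbols $\{a,b\}_{k/k}$ are torsion. Earlier examples, due to Prasanna and Srinivas, use Heegner points; see \cite{GL1}. These results treat particular symbols, whereas the conjecture concerns the symbols over all finite extensions.
\end{exmp}

\subsection{Statement of the main Theorem}
Let $E_\lambda$ be the curve $y^2=x(x-1)(x-\lambda)$. We call a pair of rational numbers $\lambda,\mu\in(0,1)$ \emph{suitable} if $\lambda\mu$ is a square in $\Q$ and none of $\lambda$, $1-\lambda$, $1-\mu$ is. Suitable pairs are dense in the unit square. Every elliptic curve over $\Q$ with full rational $2$-torsion and no rational cyclic $4$-isogeny is a twist of some $E_\lambda$ with $(\lambda,\lambda)$ suitable. The value $\lambda=1/2$ gives $y^2=x^3-x$.

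\begin{theo}\label{main}
Let $(\lambda,\mu)$ be suitable. Let $k$ be any algebraic extension of $\Q$, and let $B_1,\ldots,B_r$, $r\geq1$, be any abelian varieties over $k$. Then $K(k;E_\lambda,E_\mu,B_1,\ldots,B_r)$ is a torsion group.
\end{theo}

\subsection{An application to zero-cycles}

\begin{cor}\label{CY}
Let $(\lambda,\mu)$ be suitable and let $\Phi\in\Qb[z_1,\ldots,z_n]$ be any polynomial that is not a square. Let $X$ be a smooth projective variety over $\Qb$ birational to
\[w^2=x_1(x_1-1)(x_1-\lambda)\,x_2(x_2-1)(x_2-\mu)\,\Phi(z_1,\ldots,z_n).\]
Then $CH_0(X)=\Z$. In particular, Conjecture \ref{conj} holds for $X$.
\end{cor}

If $\Phi$ defines a smooth hypersurface of degree $2m$ in $\mathbb{P}^n$, then $X$ has geometric genus $\binom{m-1}{n}$. So $CH_0(X_\C)$ is infinite dimensional as soon as $m>n$. For $m=n+1$ we get Calabi--Yau varieties of every dimension $\geq3$ (\cite{CH}). In dimension three these are the resolutions of $(E_\lambda\times E_\mu\times E)/(\Z/2)^2$, with $E$ an arbitrary elliptic curve over $\Qb$.

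\begin{cor}\label{cube}
Let $(\lambda,\lambda)$ be suitable and let $A=E_\lambda^g$ over $\Qb$. For all $a,b,c\in A(\Qb)$,
\[[a+b+c]-[a+b]-[a+c]-[b+c]+[a]+[b]+[c]-[0]=0\quad\text{in }CH_0(A).\]
\end{cor}

These results are unconditional. The third factor is essential to our argument, and we do not prove Conjecture \ref{conj} for any surface with $p_g>0$.

\subsection{A remark about the method}
Weil restriction lets the third factor absorb the number field, so we may work over $\Q$. A moving lemma in the style of Moret-Bailly (\cite{MB}) then reduces us to a symbol $\{P,Q\}$ on two elliptic curves over a totally real field. We move this symbol in a pencil on a genus one curve of the Kummer surface, until both entries lie on twists of analytic rank one. They are then Heegner points, and symbols of Heegner points vanish for an automorphic reason.

Several techniques are borrowed. The automorphic reason is the parity condition for Yoshida lifts (see \cite{Rob}), applied to Kudla's generating series. We prove convergence of that series by Pollack's method (\cite{Pol}); over $\Q$, automatic convergence is due to Bruinier and Westerholt-Raum (\cite{BR}). The control of Selmer groups in the pencil follows Swinnerton-Dyer's method (\cite{CSS}), with Kai's theorem replacing Schinzel's hypothesis as in \cite{KP}.

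To pass from Selmer rank to analytic rank we need a $2$-converse theorem over totally real fields. Over $\Q$ such a theorem is proved in the preprints \cite{OA1}, \cite{OA2}. From them we take the idea of normalizing Heegner points by their least valuation, reducing them to ternary theta coefficients as in \cite{JK}, and comparing those through weight two Hecke traces. We use none of their results. In Appendix \ref{app} we prove the case we need, combining this idea with the prime exchange argument for Kolyvagin systems (\cite{MR}).

\subsection{Notation}
For a field $k$ we write $G_k$ for its Galois group and $V(k)=k^\times/k^{\times2}$, often viewed as an $\F_2$-vector space. The relation $a\sim b$ means that $a/b$ is a square. For a number field, $S$ is a finite set of finite places, $\cO_S$ is the ring of $S$-integers, and $(\ ,\ )_v$ is the Hilbert symbol. The quadratic twist of $E$ by $d$ is $E^{(d)}$. At an odd prime, $E$ has \emph{type $I_0^*$} if it is a ramified quadratic twist of a curve with good reduction. For an abelian group $H$ we put $H_\Q=H\otimes\Q$.

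\section{Background material}

\subsection{Somekawa K-groups}\label{somekawa}
We refer to \cite{Som} and \cite{RS} for the following facts. Symbols are multilinear and functorial in each entry. There are restriction and norm maps with the usual formulas, and a point of $B(k)$ defines a product map $K(k;A_1,\ldots,A_r)\to K(k;A_1,\ldots,A_r,B)$. By the reciprocity relation, $x\mapsto\{x_1,\ldots,x_r\}_{k(x)/k}$ induces a surjection
\[\sigma:CH_0(A_1\times\cdots\times A_r)\longrightarrow K(k;A_1,\ldots,A_r).\]
For smooth projective pointed curves $C_i$ with Jacobians $J_i$, exterior products give
\begin{equation}\label{RS}
CH_0(C_1\times\cdots\times C_r)\simeq\Z\oplus\bigoplus_{i_1<\cdots<i_\nu}K(k;J_{i_1},\ldots,J_{i_\nu}).
\end{equation}

\subsection{Two-descent}\label{descent}
Let $E:y^2=f(x)=(x-\alpha_1)(x-\alpha_2)(x-\alpha_3)$ with $\alpha_i\in k$. The group $H^1(k,E[2])=\Hom(G_k,E[2])=V(k)\otimes E[2]$ is the same for all quadratic twists of $E$. The Kummer class of a point on $dy^2=f(x)$ has coordinates $d(x-\alpha_i)$. Twisting by $d$ adds $d\otimes T$ to the class of $T\in E[2]$. The class of $T_i=(\alpha_i,0)$ lies in $V(k)\otimes T_i$ if and only if $\Delta_i=\prod_{j\neq i}(\alpha_i-\alpha_j)$ is a square. We have $\Delta_1\Delta_2\Delta_3\sim-1$. For $E_\lambda$ the $\Delta_i$ are $\lambda$, $1-\lambda$, $\lambda(\lambda-1)$.

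Over a local field, the Kummer image $\Lambda$ is its own annihilator for the product of the Hilbert and Weil pairings. Over $\mathbb{R}$, the images for $E$ and $E^{(-1)}$ meet trivially. At an odd prime let $\varpi$ be a uniformizer and $\varepsilon$ a nonsquare unit. For good reduction, $\Lambda=\varepsilon\otimes E[2]$. For type $I_0^*$, $\Lambda$ is the image of $E[2]$, so that
\begin{equation}\label{I0}
\Lambda=\{\varpi\otimes T+\varepsilon\otimes\varphi(T):T\in E[2]\}
\end{equation}
for an endomorphism $\varphi$ of $E[2]$. Its eigenvectors are the $T_i$ with $\Delta_i$ a square. Twisting by $\varepsilon$, or replacing $\varpi$ by $\varepsilon\varpi$, changes $\varphi$ to $\varphi+1$. Hence the unramified subgroup and the two Kummer images of type $I_0^*$ meet pairwise trivially.

\subsection{Shimura curves}\label{shimura}
Let $k\neq\Q$ be totally real and let $E/k$ be modular. This holds for twists of curves defined over $\Q$, by \cite{BCDT} and the base change theorem of \cite{Die}. Let $K/k$ be a CM extension with quadratic character $\eta$, and let $\chi$ be a finite order character of $\A_K^\times/K^\times\A_k^\times$. Let $\mathrm{Ram}$ be the set of places $v$ of $k$ where the local root number of $L(E/K,\chi,s)$ differs from $\eta_v(-1)$. It contains the real places. At each of its finite places, $K$ is nonsplit and the local representation of $E$ is square-integrable. The global root number is $(-1)^{|\mathrm{Ram}|}$.

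Suppose that this sign is $-1$. Let $\mathbb{B}$ be the incoherent quaternion algebra ramified at $\mathrm{Ram}$, and let $X_U$ be the Shimura curves over $k$ for the compact open $U\subset\mathbb{B}_f^\times/\A_{k,f}^\times$. The morphisms $X_U\to E$, normalized by the Hodge class and tensored with $\Q$, form the Jacquet--Langlands transfer $\pi_E$ of the representation of $E$. Let $x\in\varprojlim X_U$ be a fixed point of $K^\times$.

\begin{theo}[\cite{YZZ2}]\label{GZ}
We have $L'(E/K,\chi,1)\neq0$ if and only if $f(x)\in E(K^{\mathrm{ab}})\otimes\C$ has a nonzero $\chi$-component for some $f\in\pi_E$.
\end{theo}

For such $E$, the group $E(k)$ is finite if $L(E,1)\neq0$ (see \cite{Nek} and \cite[Chapter 1]{YZZ2}).

\subsection{Prime values of linear forms}

\begin{theo}[Kai, {\cite[\S13]{Kai}}]\label{kai}
Let $F$ be totally real, and let $\theta_1,\ldots,\theta_n\in\cO_S$ be distinct modulo every prime outside $S$. Let nonzero $(u_v,w_v)\in F_v^2$ be given for $v\in S$ and for $v$ real. There is $(u,w)\in\cO_S^2$, arbitrarily close to $(u_v,w_v)$ for $v\in S$ and arbitrarily close to it in direction for $v$ real, such that the $u-\theta_iw$ generate distinct prime ideals of $\cO_S$.
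\end{theo}

\section{Proofs of the main results}

\subsection{Symbols of CM points}
In this subsection $F$ is totally real of odd degree $d>1$, with adele ring $\A$, and $\Nm$ is the norm to $\Q$. Let $B/F$ be a quaternion algebra ramified exactly at all real places but one, and let $X_U$ be its Shimura curves.

\begin{theo}\label{CM}
Let $E_1,E_2$ be modular elliptic curves over $F$ that are not isogenous over $F$. Let $x\in\varprojlim X_U$ be a CM point and $f_i\in\pi_{E_i}$. If both $f_i(x)$ are defined over the finite extension $L/F$, then $\{f_1(x),f_2(x)\}_{L/F}=0$ in $K(F;E_1,E_2)_\Q$.
\end{theo}

\begin{proof}
Let $\mathbb{V}$ be $B$ with its reduced norm. Then $H=\mathrm{GSpin}(\mathbb{V})$ is the group of pairs in $B^\times\times B^\times$ of equal norm, and its Shimura surfaces map to $X_U\times X_U$. For $T\in\Sym_2(F)$ and a Schwartz function $\phi$ on $\mathbb{V}(\A_f)^2$, let $Z(T,\phi)$ be Kudla's weighted special zero-cycle (\cite{Kud}, \cite{YZZ1}). It is a combination of Hecke translates of the Shimura subvariety of $H_W$, cut down to dimension zero by the Hodge class. Here $W$ is a totally positive definite subspace spanned by a pair with Gram matrix $T$, and $H_W$ is its pointwise stabilizer.

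Fix a homomorphism $\ell:K(F;E_1,E_2)\to\C$ and put $a(T,\phi)=\ell\sigma((f_1,f_2)_*Z(T,\phi))$. We divide by the degree over a fixed level, so that this does not depend on the level. It is trilinear and $H(\A_f)$-invariant in $(\phi,f_1,f_2)$.

If $W$ is a CM field $K\subset B$, then $H_W$ is the diagonal $K^\times$, and its subvariety maps to the closed point under $(x,x)$, where $x$ is fixed by $K^\times$. This subvariety is $Z(T,\phi)$ for some $T$ and $\phi$. Hecke translates of $x$ can be absorbed in the $f_i$. So it suffices to show that all $a(T,\phi)$ vanish.

\smallskip
\underline{Step 1:} $a(T,\phi)=0$ unless $T$ is totally positive definite.

If $\dim W\leq1$, the contribution of $W$ is an $H_W(\A_f)$-invariant form on $\pi_{E_1}\otimes\pi_{E_2}$, since the Hodge class is Hecke invariant. The group $H_W$ contains $\{(\xi b\xi^{-1},b):b\in B^\times\}$ for some $\xi\in B^\times$. The $\pi_{E_i}$ are irreducible, self-dual and nonisomorphic, so the form is zero.

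\smallskip
\underline{Step 2:} The generating series converges.

Let $\omega$ be the Weil representation of $\Sp_4(\A_f)$, and let $W_T$ be the holomorphic Whittaker function of parallel weight $2$. If $g_\infty$ corresponds to a point with imaginary part $Y$, then $|W_T(g_\infty)|=\Nm(\det Y)e^{-2\pi\Tr(TY)}$, where the trace includes the sum over real places. Consider
\[\Theta_\phi(g)=\sum_Ta(T,\omega(g_f)\phi)W_T(g_\infty),\qquad g\in\Sp_4(\A).\]
By \cite[Theorems 1.2 and 1.3, and the proof of Theorem 1.2]{YZZ1}, this series is formally invariant under the rational Siegel parabolic. Each subseries with $T_{22}=m$ converges absolutely and is invariant under the rational Jacobi group $J(F)$. If the whole series converges absolutely, it is an automorphic form.

For $g\in\Sp_4(\A_f)$, with Levi component $\alpha\in \mathrm{GL}_2(\A_f)$ in an Iwasawa decomposition, put
\[\beta(T,g)=\frac{|a(T,\omega(g)\phi)|}{\Nm(\det T)},\qquad\Delta(T,g)=\Nm(\det T)\,|\det\alpha|^{-2}.\]
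Both are invariant under the action of $\mathrm{GL}_2(F)$ on pairs $(T,g)$. If $\beta(T,g)\neq0$, then $T$ has bounded denominators on the lattice $F^2\cap\alpha\widehat{\cO}_F^2$, and discriminant of size $\Delta(T,g)$. By reduction theory, $M(X)=\sup\{\beta(T,g):\Delta(T,g)\leq X\}$ is finite. We claim that
\begin{equation}\label{recursion}
M(X)\leq X^2M(X^{2/3})\quad\text{for large }X.
\end{equation}

Let $\Delta(T,g)\leq X$. By Minkowski's theorem we may assume that $g$ lies in a fixed compact set, and that all conjugates of $m=T_{22}$ are $O(X^{1/2d})$. Let $\vartheta(j)$, for $j\in J(\A)$, be the $m$-th subseries evaluated at $jgg'$, where $g'$ is the real Levi element $\mathrm{diag}(1,m^{-1/2})$. By Step 1 it is a holomorphic Jacobi cusp form, so $A=\sup|\vartheta|$ is finite.

The term of $\vartheta$ indexed by $T'$ is a Fourier coefficient, of absolute value
\[\beta(T',j_fg)\Nm(\det T'Y)e^{-2\pi\Tr(T'Y)}.\]
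At each real place, $Y$ ranges over the matrices with $Y_{11}=y>0$, $Y_{12}=\nu y$ and $Y_{22}=\nu^2y+1/m$. That place contributes
\[1+y\bigl(\det T'+(T'_{12}+m\nu)^2\bigr)/m\]
to $\Tr(T'Y)$. Taking $Y=T'^{-1}$ gives $\beta(T',j_fg)=O(A)$ for all $T'$ and $j_f$.

To bound $A$ we may take $j$ in a Siegel set. Then $j_f$ lies in a fixed compact set, and $y\geq c>0$ at each real place. The relevant $T'$ lie in a fixed lattice, and for $R\geq1$ the number of those with $\Tr(T'Y)\leq R$ is $O(XR^{2d})$. The terms with $\Tr(T'Y)>R$ therefore contribute $O(AXe^{-R})$. This is at most $A/2$ if $R=2\log X$. For the remaining terms, $\Nm(\det T')\leq\Nm(m)(R/c)^d$, so $\Delta(T',j_fg)\leq X^{2/3}$. Hence $A=O(XR^{2d}M(X^{2/3}))$, which proves \eqref{recursion}.

It follows that $M(X)=O(X^6)$. So $\Theta_\phi$ converges, and it is a cusp form by Step 1.

\smallskip
\underline{Step 3:} $\Theta_\phi=0$.

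Otherwise, the equivariant map $\phi\mapsto\Theta_\phi$ has a nonzero projection to an irreducible cuspidal representation $\Pi$ of $\Sp_4(\A)$. At a finite place, $\Pi_v$ is then a quotient of the Weil representation of the split space $\mathbb{V}_v$. At a real place it is the lowest weight module of weight $2$, which is the theta lift of the trivial representation of the compact group $O(4)$. The $H(\A_f)$-invariance and the unramified theta correspondence (\cite{Ral}) give
\[L^S(s,\Pi,\mathrm{std})=\zeta_F^S(s)\,L^S(s,\pi_{E_1}\times\pi_{E_2})\]
in the unitary normalization. The second factor is nonzero at $s=1$, so the product has a pole there.

By \cite[Theorem 7.2.5]{KR}, this pole implies that $\Pi$ has a nonzero theta lift to $O(\mathbb{V}')$, for a quadratic space $\mathbb{V}'$ over $F$ of dimension $4$ and trivial discriminant. After possibly changing the sign of $\mathbb{V}'$, every $\Pi_v$ occurs in the Weil representation of $\mathbb{V}'_v$. By the conservation relation (\cite{SZ}), the dimensions of first occurrence of $\Pi_v$ in two different Witt towers with the same discriminant add up to at least $12$. So $\mathbb{V}'$ is split at all finite places and definite at all real places. But $\mathbb{V}'$ is similar to the norm form of a quaternion algebra. That algebra would be ramified at exactly $d$ places, and $d$ is odd. This is a contradiction.
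\end{proof}

\subsection{Some preliminary choices}\label{choices}
From now on $(\lambda,\mu)$ is suitable. Fix a prime $p_0\equiv3\bmod4$ of good reduction for $E_\lambda$ and $E_\mu$ at which $\lambda$, and hence $\mu$, is a square. Let $S_0$ consist of $2$, $p_0$ and the bad primes of the two curves.

By Chebotarev's theorem there are infinitely many primes at which $\lambda$, $1-\lambda$, $\lambda(\lambda-1)$ are all nonsquares, and likewise for $\mu$. Choose disjoint sets $S_1$, $S_2$ of such primes for $\lambda$ and $\mu$ respectively, outside $S_0$ and each of size $2|S_0|+1$. We work with the twists
\[E_1:y^2=x(x-e_1)(x-e_1\lambda),\qquad E_2:y^2=x(x-e_2)(x-e_2\mu).\]
Here $e_i$ is the product of the primes in $S_i$ and one of $\pm1,\pm p_0$. This last factor lets us prescribe the class of $e_i$ in $V(\Q_{p_0})$, and it is chosen in Lemma \ref{special}.

Each $E_i$ has a square-integrable local representation at some prime of $S_0\setminus\{p_0\}$. Indeed, either $j(E_i)\notin\Z$, or $E_i$ is a twist of $y^2=x^3-x$, which is supercuspidal at $2$.

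Let $\widetilde{A}\to E_1\times E_2$ be the isogeny of degree $2$ obtained by adjoining a square root of $\kappa=x(Q)/x(P)$. Let $(P,Q)$ be the image of a point of $\widetilde{A}$ over a field $F$. Rescaling $x$ on $E_2$ by the square $\kappa$, we get $x(P)=x(Q)$ and equations
\[E_1:y_1^2=f_1=x(x-a_1)(x-a_2),\qquad E_2:y_2^2=f_2=x(x-b_1)(x-b_2).\]
We have $a_1a_2\sim b_1b_2\sim\lambda$ and $a_1b_1\sim e_1e_2$. Let $C$ be the normalized fibre product of $E_1$ and $E_2$ over the $x$-line. It is the double cover, defined by $\sqrt{f_1}$, of the genus one curve
\[H:y^2=(x-a_1)(x-a_2)(x-b_1)(x-b_2),\qquad y=y_1y_2/x.\]
The cover is branched at the points $r_1,r_2$ over $x=0$ and $r_3,r_4$ over $x=\infty$. All four are rational.

Let $z\in H(F)$ be the image of $(P,Q)$, and let $t:H\to\mathbb{P}^1$ be given by the linear system $|2z|$. Its ramification points are the translates of $z$ by $2$-torsion, so they are rational too. Let $t_1=t(z),t_2,t_3,t_4$ be their images, and put $s_j=t(r_j)$. We choose the coordinate $t$ so that these eight values are finite.

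We say that $(P,Q)$ is \emph{general} if the $a_i,b_i$ are distinct, the $s_j$ are distinct, and $f_1$ has no zero or pole at a ramification point of $t$. This defines a dense open subset of $\widetilde{A}$, on which the eight values $t_i,s_j$ are distinct.

\begin{lem}\label{special}
For some choice of $e_1,e_2$ there is a nonempty open set $\Omega\subset\widetilde{A}(\Q_{p_0})$ of general points with the following property. Some fibre of $t$ consists of distinct points $h_1,h_2\in H(\Q_{p_0})$ such that $d=f_1(h_1)\sim f_1(h_2)$, both $E_i^{(d)}$ have type $I_0^*$, and $(x(h_1)-a_1)(x(h_2)-a_1)$ is a nonsquare.
\end{lem}

\begin{proof}
The property is open, so one point suffices. Start with $(a_1,a_2)=(1,\lambda)$ and $(b_1,b_2)=(c^2,c^2\mu)$, for some $c$ making these distinct. Since $-1$ is a nonsquare, we can choose the labels so that $y(r_1)$ is a square and $y/x^2=1$ at $r_3$.

The functions $(x-a_1)/(x-\alpha)$, for $\alpha=a_2,b_1,b_2$, take square values at $r_1$ and $r_3$. So $r_1-r_3$ is divisible by $2$ in the Jacobian, and $r_1+r_3\in|2z|$ for some $z\in H(\Q_{p_0})$. Let $h_1+h_2\in|2z|$, with $h_1$ near $r_1$ and $h_2$ near $r_3$. The differential $dx/y$ has trace zero to $\mathbb{P}^1$, which shows that $x(h_1)x(h_2)$ tends to the square $y(r_1)$.

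Choose $x(h_1)$ small and of odd valuation. Then $f_1(h_1)\sim x(h_1)\sim x(h_2)\sim f_1(h_2)$ has odd valuation, and so does $(x(h_1)-1)(x(h_2)-1)$. Perturb $z$ and $h_2$ to make $z$ general, and take $e_1\sim e_2\sim f_1(z)$ in $\Q_{p_0}$. After rescaling $x$ by $e_1$, the point $z$ lifts to $C$ and comes from $\widetilde{A}(\Q_{p_0})$. The rescaling preserves the stated properties.
\end{proof}

\begin{defn}\label{good}
A \emph{good point} is a general point of $\widetilde{A}(F)$, where $F$ is totally real of odd degree $>1$, the primes of $S_0\cup S_1\cup S_2$ other than $p_0$ split completely in $F$, and the point lies in $\Omega$ at some place $v_0$ with $F_{v_0}=\Q_{p_0}$.
\end{defn}

\subsection{Selmer groups in the pencil}\label{pencil}
Fix a good point. Write $F(H)=F(t,\sqrt{D})$, and let $D'$ and $D''$ be the norms of $f_1$ and $x-a_1$ to $F(t)$. Up to squares,
\[D=c\prod_i(t-t_i),\qquad D'=c'\prod_j(t-s_j),\qquad D''=c''(t-s_3)(t-s_4).\]
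The values $D(s_j)$ are squares, since the $r_j$ are rational. The values $D'(t_i)$ and $D''(t_i)$ are squares, being norms evaluated at branch points.

Comparing divisors, the functions $(t-t_1)(t-t_i)$, $i=2,3,4$, agree up to constants and squares in $F(H)$ with the functions $(x-a_1)(x-\alpha)$, $\alpha=a_2,b_1,b_2$. Evaluating at $r_1$ and $r_3$, we get
\begin{equation}\label{cross}
\{(s_1-t_1)(s_1-t_i)(s_3-t_1)(s_3-t_i):i=2,3,4\}=\{\lambda,\ e_1e_2,\ \lambda e_1e_2\}\quad\text{in }V(F).
\end{equation}
These three classes are nontrivial, because $[F:\Q]$ is odd. For $I\subset\{1,2,3,4\}$ of even size put $\xi_I=\prod_{i\in I}(t-t_i)$ and $\xi'_I=\prod_{j\in I}(t-s_j)$. From \eqref{cross} we deduce:
\begin{itemize}
\item[$(*)$] If a constant multiple of $\xi_I$ takes square values at all $s_j$, then it lies in $\langle D\rangle$ modulo squares. If a constant multiple of $\xi'_I$ takes square values at all $t_i$, then it lies in $\langle D',D''\rangle$ modulo squares.
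\end{itemize}

Choose a finite set $S$ of finite places of $F$, containing those above $S_0\cup S_1\cup S_2$. We take it so large that $\cO_S$ has narrow class number one, the constants above and the differences of the $t_i,s_j$ are units, $t_i,s_j\in\cO_S$, and the curves, maps and marked points have good reduction outside $S$.

Next we choose local parameters $\tau_v\in F_v$.
\begin{itemize}
\item At $v_0$, take the fibre given by Lemma \ref{special}.
\item At the other $v\in S$, take a fibre consisting of two distinct $F_v$-points so close to $z$ that $f_1$ is a square at both and $D''(\tau_v)$ is a square.
\item At real $v$, take $\tau_v$ near $s_1$ with $D(\tau_v)>0$ and $D'(\tau_v)<0$.
\end{itemize}
For $v\in S$, both $D(\tau_v)$ and $D'(\tau_v)$ are squares, and $f_1$ has the same class $d_v$ at the two points of the fibre. Put
\[V=\bigoplus_{v\in S}V(F_v),\qquad g=(D''(\tau_v))_{v\in S}\in V.\]
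The vector $g$ is nonzero and supported at $v_0$. Let $\Lambda_i\subset V\otimes E_i[2]$ be the sum of the Kummer images of the $E_i^{(d_v)}(F_v)$. Orthogonals in $V$ refer to the Hilbert pairing.

\begin{lem}\label{linear}
There is a subspace $Z\subset V$ containing $g$ such that, for $i=1,2$,
\[(Z^\perp\otimes E_i[2])\cap\Lambda_i=0,\qquad\dim\,(Z\otimes E_i[2])\cap\Lambda_i=1.\]
\end{lem}

\begin{proof}
The dimension of $V$ is $2|S|+[F:\Q]$, which is odd. It suffices to construct $Z^\perp\subset g^\perp$ of dimension $(\dim V-1)/2$ with the first property. The second then follows by duality.

Let $V_0$ be the part of $V$ above $S_0$, of dimension $2n+1$. Let $\Lambda_{i,0}$ be the corresponding part of $\Lambda_i$, and put $W=g^\perp\cap V_0$. At $v_0$ not all the $\Delta_j$ are squares, since $-1$ is not. So $\varphi$ in \eqref{I0} is not a scalar there, and $g\otimes E_i[2]\not\subset\Lambda_{i,0}$. By duality, the image of $W\otimes E_i[2]$ modulo $\Lambda_{i,0}$ has dimension at least $2n$.

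Identify $E_i[2]$ with $\F_4=\F_2[\zeta]$. Suppose $W\otimes\F_4$ surjects onto an $\F_2$-space of dimension $\geq2$. Then for some $\theta$ the images of $\theta$ and $\zeta\theta$ are independent, because three subspaces of codimension $\geq2$ cannot cover a vector space. Applying this $n$ times gives an $\F_4$-linear map $\Theta_i:\F_4^n\to W\otimes\F_4$ that is injective modulo $\Lambda_{i,0}$. Write
\[\Theta_i(T_1,\ldots,T_n)=\sum_{k=1}^n\sum_{e=1}^2\beta_{ike}\otimes\zeta^eT_k,\qquad\beta_{ike}\in W.\]

There are $(2|S_0|+1)[F:\Q]\geq2n$ places above $S_i$. Choose distinct ones $v(i,k,e)$. At each place above $S_i$, the endomorphism $\varphi$ for $E_i$ has no eigenvector. So we can choose the uniformizer at $v(i,k,e)$ to make $\varphi=\zeta^{-e}$. Put $\beta_v=\beta_{ike}$ for $v=v(i,k,e)$, and $\beta_v=0$ otherwise. Let $Z^\perp$ be spanned by
\[y_k=\sum_{i,e}\varepsilon_{v(i,k,e)}\quad(1\leq k\leq n),\qquad y_v=\varpi_v+\beta_v\quad(v\in S\text{ not above }S_0).\]

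Suppose $\sum y_k\otimes T_k+\sum y_v\otimes T_v\in\Lambda_i$. The condition at $v=v(i,k,e)$ gives $T_v=\zeta^eT_k$. The conditions at the other places not above $S_0$ give $T_v=0$. The condition above $S_0$ now reads $\Theta_i(T_1,\ldots,T_n)\in\Lambda_{i,0}$, so all $T_k$ vanish. This proves the first property, and also the independence of the generators.
\end{proof}

A \emph{datum} consists of disjoint finite sets $\Sigma,\Sigma'$ of primes outside $S$, and of points $(u_v,w_v)\in F_v^2$ for $v$ real or in $S\cup\Sigma\cup\Sigma'$, subject to the following conditions. Put $L_i=u-t_iw$ and $L'_j=u-s_jw$.
\begin{itemize}
\item For $v$ real or in $S$, $(u_v,w_v)=(\tau_v,1)$.
\item For $v\in\Sigma$, $w_v$ is a unit and one $L_i$ has valuation $1$. We say that $v$ is \emph{attached} to $t_i$.
\item For $v\in\Sigma'$, $w_v$ is a unit and one $L'_j$ has valuation $1$. We say that $v$ is attached to $s_j$.
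\end{itemize}
A \emph{realization} is an approximation $(u,w)$ given by Theorem \ref{kai} for the set $S\cup\Sigma\cup\Sigma'$, close enough to preserve the local square classes of $w$ and the eight forms, and the properties of the $\tau_v$. Let $\fp_i,\fp'_j$ be the primes generated by $L_i,L'_j$. Put $\tau=u/w$, $\cP=\Sigma\cup\{\fp_i\}$ and $\cP'=\Sigma'\cup\{\fp'_j\}$. Define subgroups of $V(F)$ by
\begin{align*}
Y&=\{\text{totally positive $(S\cup\cP)$-units that are squares at all primes of $\cP'$}\},\\
Y'&=\{\text{$(S\cup\cP')$-units that are squares at all primes of $\cP$}\}.
\end{align*}
Then $D(\tau)\in Y$ and $D'(\tau),D''(\tau)\in Y'$. By reciprocity, the images of $Y$ and $Y'$ in $V$ are orthogonal.

\begin{lem}\label{realize}
There is a realization for which localization induces isomorphisms
\[Y/\langle D(\tau)\rangle\simeq Z^\perp,\qquad Y'/\langle D'(\tau)\rangle\simeq Z.\]
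\end{lem}

\begin{proof}
Let $\gamma$ be an $(S\cup\Sigma\cup\Sigma')$-unit. Its residue symbol at $\fp'_j$ is $[\gamma]'_j=\prod_v(\gamma,L'_j(u_v,w_v))_v$, where $v$ runs over the places of the datum. So it depends only on the datum. The same holds for its residue symbol $[\gamma]_i$ at $\fp_i$. We start with $\Sigma=\Sigma'=\emptyset$.

\smallskip
\underline{Step 1:} We construct elements of $Y$.

Let $\eta\in Z^\perp$. Add to $\Sigma$ primes $\fl_1,\fl_2$, attached to $t_1,t_2$, such that $\fl_1\fl_2$ has a totally positive generator $\gamma$ with image $\eta$ in $V$. The prime $\fl_2$ is arbitrary, and Dirichlet's theorem then provides $\fl_1$. For $I$ of even size, reciprocity gives
\[\prod_{j\in I}[\gamma]'_j=\Bigl(\frac{\xi'_I(t_1)\xi'_I(t_2)}{\fl_2}\Bigr)\prod_{v\in S}\bigl(\eta_v,\xi'_I(\tau_v)\xi'_I(t_1)\bigr)_v.\]
For $I=\{1,2,3,4\}$ this is $1$, because the $D'(\tau_v)$ are squares. For $I=\{3,4\}$ it is $1$, because $\eta\perp g$. For $I=\{1,3\}$ we make it $1$ by the choice of $\fl_2$, using \eqref{cross}. So the four symbols $[\gamma]'_j$ agree. Scaling the local point at $\fl_1$ by a unit gives them either sign.

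We do this for a basis of $Z^\perp$ with the sign $+1$, and call $U$ the group generated by the resulting elements. We do it once more with $\eta=0$ and the sign $-1$, and call the result $\gamma_*$.

\smallskip
\underline{Step 2:} We construct elements of $Y'$.

For $\eta'\in Z$, add to $\Sigma'$ primes $\fl'_1,\fl'_3$ attached to $s_1,s_3$. We ask that their product have a totally positive generator $\gamma'$ with image $\eta'$ that is a square at $\Sigma$, and that $\langle U,\gamma_*\rangle$ consist of squares at $\fl'_3$. By reciprocity this group then consists of squares at $\fl'_1$ too. So the symbols of Step 1 are unchanged.

The formula of Step 1 holds with the $s_j$ and $t_i$ interchanged. For $I=\{1,2,3,4\}$ it gives $1$, because the $D(\tau_v)$ are squares. The group $\langle U,\gamma_*\rangle$ contains no nontrivial class of an $S$-unit. So by \eqref{cross} we can still choose $\fl'_3$ to get $1$ for $I=\{1,2\}$ and $I=\{1,3\}$.

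As before we obtain a group $U'$, lifting a complement of $\langle g\rangle$ in $Z$, on which all $[\ ]_i$ are $1$. We also obtain $\gamma'_*$, with trivial image in $V$ and all $[\gamma'_*]_i=-1$.

Now $U\subset Y$ and $U'\subset Y'$. By orthogonality, the images of $Y$ and $Y'$ in $V$ are exactly $Z^\perp$ and $Z$.

\smallskip
\underline{Step 3:} We remove the remaining elements.

By reciprocity with $\gamma'_*$, an element of $Y$ has odd valuation at an even number of the $\fp_i$. So it is $\xi(\tau)$ for a unique class $\xi=\gamma\xi_I$, with $\gamma$ an $(S\cup\Sigma)$-unit. The conditions for $\xi(\tau)\in Y$ are that $\xi(\tau_v)>0$ at real places, that $\xi(s_j)$ be a square at the primes attached to $s_j$, and that $[\xi(s_j)]'_j=1$. Thus $Y$, as a group of such $\xi$, depends only on the datum. The same holds for $Y'$, using $\gamma_*$.

Suppose $\xi\in Y$ is not in $U\cdot\langle D\rangle$. We claim that $\xi(s_j)\notin\langle U,\gamma_*\rangle$ for some $j$. Otherwise the four classes $\xi(s_j)$ coincide, since their ratios are $S$-units. Then $(*)$ gives $\xi\in\langle U,\gamma_*,D\rangle$, which contradicts $\gamma_*\notin Y$.

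Add to $\Sigma'$ a prime attached to this $s_j$, at which $\langle U,\gamma_*\rangle$ consists of squares and $\xi(s_j)$ is a nonsquare. This preserves all properties from Steps 1 and 2, and replaces $Y$ by a hyperplane. The new $Y'$ contains the old one.

The Selmer group dual to $Y$ is $\ker(Y'\to V)$, of dimension $\dim Y'-\dim Z$. By Poitou--Tate duality, $\dim Y-\dim Y'-|\Sigma|+|\Sigma'|$ is therefore constant. So $Y'$ has not changed.

Repeating this gives $Y=U\cdot\langle D\rangle$. The symmetric procedure then gives $Y'=U'\cdot\langle D',D''\rangle$ without changing $Y$.
\end{proof}

Fix such a realization. The fibre of $t$ over $\tau$ is a closed point $h$ of $H$. Its residue field $M=F(\sqrt{D(\tau)})$ is totally real and split at $S$. Put $d=f_1(h)\in M^\times$ and $A_i=E_i^{(d)}$ over $M$. The point of $C$ above $h$ gives points $P_h\in A_1(M)$ and $Q_h\in A_2(M)$.

Let $\fq_0$ be the prime of $M$ above $\fp'_3$ at which $h$ reduces to $r_3$. Let $\fq_1$ be the prime above $\fp'_1$ at which it reduces to $r_1$. Both $x(h)$ and $d$ have odd valuation at these primes, so the $A_i$ have type $I_0^*$ there.

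\begin{prop}\label{selmer}
We have $\dim\Sel_2(A_i/M)=3$ for $i=1,2$. The Kummer classes of $P_h$ and $Q_h$ are unramified at $\fq_0$, ramified at $\fq_1$, and surjective as maps $G_M\to A_i[2]$.
\end{prop}

\begin{proof}
We use the exact sequence $H^1(F,E_i[2])\xrightarrow{\res}H^1(M,E_i[2])\xrightarrow{\mathrm{cor}}H^1(F,E_i[2])$. Outside $S$, the extension $M/F$ is ramified exactly at $\cP$. The primes of $\cP'$ split, and $d$ has odd valuation at exactly one prime above each of them and at no other prime outside $S$. Above each real place, $d$ takes both signs.

Suppose $\res(a)$ is a Selmer class. At real places and at $\cP'$, the class $a$ lies in two Kummer images that meet trivially. It is unramified outside $S\cup\cP$, and its image in $V\otimes E_i[2]$ lies in $\Lambda_i$. So $a\in Y\otimes E_i[2]$, and Lemmas \ref{linear} and \ref{realize} give $a\in D(\tau)\otimes E_i[2]$. Hence $\res(a)=0$, and $\mathrm{cor}$ is injective on the Selmer group.

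The norm of a unit in a tamely ramified quadratic extension is a square. So $\mathrm{cor}$ maps the Selmer group to those classes of $Y'\otimes E_i[2]$ whose image lies in $\Lambda_i$. By the two lemmas, these form a space of dimension $2+1$.

The class of $P_h$ has coordinates $(x-a_1)(x-a_2)$, $x(x-a_2)$, $x(x-a_1)$, evaluated at $h$. All three have even valuation at $\fq_0$, and the last two have odd valuation at $\fq_1$. Up to squares in $M$, the first is an $S$-unit of $F$ times $L_1L_k$, for some $k\neq1$. This element has odd valuation at exactly two of $\fp_1,\ldots,\fp_4$, so it is not a square in $M$. Hence the class is surjective. It does not come from $A_1[2]$, whose nonzero classes are ramified at $\fq_0$. So the dimension is exactly $3$. The same argument applies to $Q_h$.
\end{proof}

\subsection{The case of two elliptic curves}
We need the following converse theorem. Its proof is independent of the rest of the paper and is given in Appendix \ref{app}.

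\begin{theo}\label{converse}
Let $k\neq\Q$ be totally real. Let $A/k$ be a modular elliptic curve with $A[2]\subset A(k)$ and root number $-1$, whose local representation at some finite place is square-integrable. Assume that $\dim\Sel_2(A)=3$. Assume also that there are odd primes $\fq_0,\fq_1$ of type $I_0^*$, and a class $s\in\Sel_2(A)$ that is unramified at $\fq_0$, ramified at $\fq_1$, and surjective as a map $G_k\to A[2]$. Then $L'(A,1)\neq0$.
\end{theo}

\begin{prop}\label{two}
If $(P,Q)$ comes from a good point over $F$, then $\{P,Q\}_{F/F}$ is torsion in $K(F;E_1,E_2)$.
\end{prop}

\begin{proof}
Keep the notation of \S\ref{pencil} and put $L=M(\sqrt d)$. The divisors $h$ and $2z$ are linearly equivalent on $H$. Pulling back to $C$ and applying $\sigma$ gives
\[4\{P,Q\}_{F/F}=\{P_h,Q_h\}_{L/F}.\]

The norm $N_{M/F}(d)\sim D'(\tau)$ is totally negative. So the Galois closure of $L/F$ is dihedral of order $8$, and it is cyclic over the CM field $K=F(\sqrt{D(\tau)D'(\tau)})$. A faithful character $\chi$ of this cyclic group is trivial on $\A_F^\times$. Its induction to $F$ is also induced from the quadratic character of $L/M$. Hence $L(E_i/K,\chi,s)=L(A_i/M,s)$.

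All places of $S$ split in $K$, and $E_i$ has good reduction elsewhere. So for both curves the set $\mathrm{Ram}$ of \S\ref{shimura} is the set of real places. The root numbers are therefore $-1$, and the Shimura curves are those of Theorem \ref{CM}. The curves $A_i$ are modular. Each has a square-integrable place, since the primes of $S_0\setminus\{p_0\}$ split completely in $M$. Proposition \ref{selmer} and Theorem \ref{converse} give $L'(E_i/K,\chi^{\pm1},1)\neq0$.

Let $x$ be a CM point for $K$. By Shimura reciprocity, $W_i=\{f(x):f\in\pi_{E_i}\}$ is a $G_K$-stable subspace of $E_i(\overline F)_\Q$. The $\chi^{\pm1}$-eigenspaces of $E_i(\overline F)\otimes\C$ have dimension $\operatorname{rank}A_i(M)\leq1$. By Theorem \ref{GZ} they lie in $W_i\otimes\C$. Hence $P_h\in W_1$ and $Q_h\in W_2$.

Finally, $E_1$ and $E_2$ are not isogenous over $F$, since only $E_2$ has good reduction above $S_1$. By Theorem \ref{CM}, the symbol $\{P_h,Q_h\}_{L/F}$ is torsion.
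\end{proof}

\subsection{The case of three or more factors}

\begin{lem}\label{moving}
Let $A$ be an abelian variety over $\Q$ of dimension $\geq2$, and let $A^\circ\subset A$ be dense open. Let $\Sigma$ be a finite set of places, $p_0\notin\Sigma$ a prime, and $\Omega\subset A(\Q_{p_0})$ a nonempty open set. Then $CH_0(A)_\Q$ is generated by the closed points $y\in A^\circ$ of odd degree $>1$ such that $\Sigma$ splits completely in $\Q(y)$ and $y$ has a $\Q_{p_0}$-point in $\Omega$.
\end{lem}

\begin{proof}
Algebraic points are dense in $A(\Q_{p_0})$. So by Bertini's theorem, any closed point of $A$ lies on a smooth geometrically connected curve $C$ that contains the origin $o$ and meets $\Omega\cap A^\circ$. Let $J$ be the Jacobian of $C$ and $g$ its genus.

For $v\in\Sigma$, the classes $x-o$ with $x\in C(\Q_v)$ generate an open subgroup $N_v$ of the compact group $J(\Q_v)$. Let $O_n\subset N_v$ be the set of classes $x_1+\cdots+x_n-no$ with distinct $x_i\in C(\Q_v)$. For $n,n'>2g$, the set $O_n$ is open and its differences generate $N_v$. Moreover $O_n+O_{n'}\subset O_{n+n'}$, because the linear systems involved have no base points. A translate of $O_n$ containing $0$ generates $N_v$ as a semigroup, and by compactness finitely many summands suffice. Hence $O_n=N_v$ for all large $n$.

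Let $\alpha\in J(\Q)$ lie in all the $N_v$, and let $n$ be large and odd. For $v\in\Sigma$, the linear system $|\alpha+no|$ has a reduced totally split member over $\Q_v$. Over $\Q_{p_0}$ it has a member with a simple point in $\Omega$. These conditions are open. The universal divisor is a projective bundle over $C$, so it is irreducible. Hilbert irreducibility with weak approximation (\cite{Eke}) gives a member $y_\alpha$ that is a closed point of the required kind.

Now $y_0=no$ and $y_\alpha-y_0=\alpha$ in $CH_0(C)$. The allowed $\alpha$ form a subgroup of finite index in $J(\Q)$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $K(\Q;E_1,E_2,R)_\Q=0$ for every abelian variety $R$ over $\Q$. This group is a quotient of $CH_0(\widetilde{A}\times R)_\Q$. By Lemma \ref{moving} it is generated by symbols $\{P,Q,c\}_{F/\Q}$ in which $(P,Q)$ comes from a good point over $F$. Such a symbol is the norm of the product of $\{P,Q\}_{F/F}$ with $c$. It is torsion by Proposition \ref{two}.

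Using products and norms, it remains to show that $\{a,b,c\}_{L/L}\in K(L;E_\lambda,E_\mu,B)$ is torsion, for a number field $L$ and an abelian variety $B/L$. Restriction is injective modulo torsion. So we may assume that $L/\Q$ is Galois and contains $\sqrt{e_1}$ and $\sqrt{e_2}$. Then $E_\lambda\simeq E_1$ and $E_\mu\simeq E_2$ over $L$.

Let $R$ be the Weil restriction of $B$ to $\Q$, so that $R_L=\prod_\gamma B^\gamma$ with $\gamma\in\mathrm{Gal}(L/\Q)$. Let $\iota:B\to R_L$ and $p:R_L\to B$ be the inclusion of and the projection onto the factor $\gamma=1$. We have
\[\res_{L/\Q}\{a,b,\iota c\}_{L/\Q}=\sum_\gamma\{\gamma a,\gamma b,\gamma(\iota c)\}_{L/L}.\]
The map $p$ kills $\gamma(\iota c)$ for $\gamma\neq1$. So $\{a,b,c\}_{L/L}$ is the image of an element of the torsion group $K(\Q;E_1,E_2,R)$.
\end{proof}

\section{Applications}
In this section all varieties are over $\Qb$.

\subsection{Calabi--Yau varieties}
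\begin{proof}[Proof of Corollary \ref{CY}]
Let $Y$ be a smooth projective model of $y^2=\Phi$, equivariant for the involution and mapping to $\mathbb{P}^n$. Let $\Gamma\simeq(\Z/2)^2$ act on $E_\lambda\times E_\mu\times Y$ through the involutions of an even number of factors. The quotient is birational to $X$. Since $CH_0$ is a birational invariant, $CH_0(X)_\Q$ is a quotient of the $\Gamma$-coinvariants of $CH_0(E_\lambda\times E_\mu\times Y)_\Q$.

These coinvariants are generated by products $\alpha\times\beta\times\gamma$ of zero-cycles that are all three invariant, or all three anti-invariant. The three quotients by the involutions are rational, so the invariant products span a line. Anti-invariant cycles have degree zero, and $\gamma$ comes from the Jacobian $J$ of a smooth connected curve in $Y$. By \eqref{RS}, the product then comes from $K(\Qb;E_\lambda,E_\mu,J)_\Q$, which is zero by Theorem \ref{main}.

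So the degree zero part of $CH_0(X)$ is torsion. It surjects onto $\mathrm{Alb}_X(\Qb)$, so $\mathrm{Alb}_X=0$. By Roitman's theorem (\cite{Roi2}) its torsion injects into $\mathrm{Alb}_X(\Qb)$, so it vanishes.
\end{proof}

\subsection{Powers of an elliptic curve}
\begin{proof}[Proof of Corollary \ref{cube}]
In the decomposition \eqref{RS} of $CH_0(E_\lambda^g)$, the summands with $\nu\geq3$ are torsion by Theorem \ref{main}. They vanish by Roitman's theorem. The remaining components of $[a]$ are $1$, the coordinates $a_i$, and the symbols $\{a_i,a_j\}$. So $a\mapsto[a]$ is a polynomial map of degree at most $2$, and its third difference is zero.
\end{proof}

\appendix
\section{A 2-converse over totally real fields}\label{app}
In this appendix we prove Theorem \ref{converse}.

\subsection{A family of Heegner points}
Friedberg and Hoffstein (\cite[Theorem B]{FH}) consider the quadratic twists with prescribed local components at a finite set of places, containing the bad and the real ones. If their common sign is $+1$, infinitely many have nonzero central value. If it is $-1$, infinitely many have nonzero central derivative.

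The local component at the square-integrable place can be chosen to give either sign. So there is a totally positive $q_0\in\cO_k$, of valuation $1$ at $\fq_0$ and $0$ at $\fq_1$, such that $E=A^{(-q_0)}$ satisfies $L(E,1)\neq0$. The curve $E$ has good reduction at $\fq_0$ and type $I_0^*$ at $\fq_1$.

Choose $S$ not containing $\fq_0$, but containing every other prime that divides $2q_0$ or is bad for $A$. Enlarge it so that $\cO_S$ has narrow class number one and some $S$-unit is a nonsquare modulo $\fq_0$. From now on, primes of $\cO_S$ are represented by totally positive generators.

Let $\cN$ be the set of totally positive squarefree $n\in\cO_S$ with $n\sim q_0$ in $k_v$ for all $v\in S$. By reciprocity, $\cN$ contains no unit. For $n\in\cN$ put $K_n=k(\sqrt{-n})$ and $A_n=E^{(-n)}$, so that $A_{q_0}=A$. The $A_n$ have the same Kummer images at $S$ and at the real places. Call a class in $H^1(k,E[2])$ \emph{allowed} if it lies in these images. Then:
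\begin{equation}\label{unique}
\text{the only nonzero allowed class unramified outside $S$ is $s$.}
\end{equation}
Indeed, reciprocity with the classes of $A[2]$ shows that such a class is trivial at $\fq_0$. So it lies in $\Sel_2(A)$, and $s$ is the only nonzero element of that group unramified at $\fq_0$.

The quaternion algebra $\mathbb{B}$ attached to $(E,K_n,1)$ is incoherent, independent of $n$, and split at the finite places outside $S$. For $v\in S$, fix anticommuting invertible pure quaternions $i_v,j_v\in\mathbb{B}_v$, with $i_v$ of norm $q_0$.

Let $f\in\pi_E$ be spherical outside $S$ and an eigenvector of every $j_v$. Let $U=U_SU^S$ fix $f$, with $U^S$ maximal and $U_S$ torsion free and normalized by the $j_v$. Multiplying by an integer, we may assume that $f:X_U\to E$ is a morphism with $j_vf=\pm f$, and with $T_\ell f=a_\ell f$ for all $\ell\notin S$. Every $a_\ell$ is even, since $E[2]$ is rational.

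A \emph{vector} will mean a pure quaternion $\xi\in\mathbb{B}_f$ that is integral outside $S$ and proportional to $i_v$ at each $v\in S$. Suppose $\xi$ has norm $nc^2$, with $n\in\cN$ and $0\neq c\in\cO_S$. It defines an embedding of $K_n$, whose fixed points give two conjugate $K_n$-rational CM cycles $Z(\xi)$ and $\overline{Z}(\xi)$ on $X_U$. Put
\[y(\xi)=f(Z(\xi))-f(\overline{Z}(\xi))\in A_n(k).\]
This point is defined up to sign, and signs will play no role. For $c=1$ it depends only on $n$, and we call it $y(n)$.

The $U^S$-orbits of the components $\xi^S$ of norm $nc^2$ are indexed by conductor exponents $0\leq e_\ell\leq\ord_\ell c$. The vector is primitive at $\ell$ exactly when $e_\ell=\ord_\ell c$. Let $\chi\in\{0,\pm1\}$ be the residue symbol of $-n$ at $\ell$. The norm relations for CM points give $y(\xi)=\pm\prod_\ell u_{e_\ell}(\ell)\cdot y(n)$, where
\begin{equation}\label{norm}
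u_0=1,\quad u_1=a_\ell-1-\chi,\quad u_2=a_\ell u_1-(\Nm\ell-\chi),\quad u_{e+1}=a_\ell u_e-\Nm\ell\cdot u_{e-1}\ \ (e\geq2).
\end{equation}
If $\ell\nmid n$, then $u_e$ is even for all $e\geq1$. If $\ell\mid n$, then $u_1$ is odd.

By \cite{FH}, $L'(A_n,1)\neq0$ for some $n\in\cN$. Apply Theorem \ref{GZ} to this $n$. By \eqref{norm} the test vector may be taken spherical outside $S$, and then replaced by one of its eigencomponents for the $j_v$. Since $E(k)$ is finite, we get an $f$ for which this $y(n)$ has infinite order. We fix this $f$. By Theorem \ref{GZ} again, it suffices to show that $y(q_0)$ has infinite order.

Let $v(n)$ be the largest $j\leq\infty$ with $y(n)\in2^jA_n(k)+A_n(k)_{\mathrm{tors}}$, and put
\[m=\min_{n\in\cN}v(n)<\infty.\]
The $2$-primary torsion of $A_n(k)$ is $A_n[2]$. So if $v(n)\geq j$, then $y(n)/2^j$ defines a Selmer class modulo the image of $A_n[2]$. For a prime $q\mid n$, let $\kappa_j(n;q)$ be its unique representative that is trivial at $q$. It is nonzero exactly when $v(n)=j$.

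\subsection{Test primes and theta series}
Put $N=m+3$. A prime $\fp\notin S$ is a \emph{test prime} for $n$ if it is inert in $K_n$ and $\Fr_\fp$ acts as $-1$ on $E[2^N]$.

Let $c$ be a nonzero allowed class that is unramified at some prime $q\mid n$. Then $c(\Fr_\fp)\neq0$ for infinitely many test primes $\fp$ for $n$. To see this, start with a generator of tame inertia at $\fq_1$, which acts as $-1$ on $T_2E$. Suppose $c$ vanishes on it. Then $c\neq s$, so by \eqref{unique} $c$ is ramified at a prime outside $S$, and we multiply by an inertia element there. If necessary, multiply also by an inertia element at $q$, to act nontrivially on $K_n$. Now apply Chebotarev's theorem.

Choose $n_*$ with $v(n_*)=m$. If $n_*/q_0$ is an $S$-unit, it is a square because $\cO_S$ has class number one, and we are done. Otherwise $n_*$ has a prime factor different from $\fq_0$. The same argument, using inertia at $\fq_0$ as well, gives a common test prime $\fp_0$ for $n_*$ and $q_0$ with $s(\Fr_{\fp_0})\neq0$. \emph{We replace $\cN$ by the subset of those $n$ for which $\fp_0$ is a test prime.} This does not change $m$.

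Let $\fp$ be a test prime for $n$. Define $\psi:E(\F_{\fp^2})\to T_2E/2^N$ by $\psi(R)=(\Fr_\fp^2-1)(2^{-N}R)$. For a vector $\xi$ of norm $nc^2$ prime to $\fp$, let $\psi(\xi)$ be its value on the reduction of $f(Z(\xi))$. Up to sign, this is the value at $\Fr_\fp$ of the $2^N$-Kummer cocycle of $y(\xi)$. So for $c=1$ and $j\leq\min(v(n),m+1)$,
\begin{equation}\label{test}
2^{-j}\psi(\xi)\equiv\kappa_j(n;q)(\Fr_\fp)\pmod2.
\end{equation}
We treat the two coordinates of $\psi$ separately, without further mention.

Let $d$ be a product of distinct primes. Let $S'$ be a finite set containing $S$, $\fp_0$, $\fp$ and the primes of $d$. Put $\mathcal{A}=\prod_{v\in S}k_v^\times\times\prod_{v\in S'\setminus S}\cO_v^\times$. Let $\ell$ be either $1$ or a prime outside $S'$, and let $G$ be the Galois group of the maximal extension of $k$ unramified outside $S'$, $\ell$ and $\infty$. Let $\nu_0\in\mathcal{A}$ be such that $d\ell\nu_0\sim q_0$ at $S$, and $-d\ell\nu_0$ is a nonsquare unit at $\fp_0$ and at $\fp$.

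\begin{lem}\label{theta}
There is a neighbourhood $\mathcal{U}$ of $\nu_0$ with the following property. For totally positive $\nu\in\cO_S\cap\mathcal{U}$ put $c(\nu)=\sum\pm\psi(\xi)$, with suitable signs. The sum runs over the $U^S$-orbits of the $\xi^S$ of norm $d\ell\nu$, and only over those primitive at $\ell$ if $\ell\neq1$. Suppose that all $c(\nu)$ are divisible by $2^j$, where $j\leq m+1$. Then $2^{-j}c(\nu)\equiv b(\nu)\bmod2$, for integers of the form
\begin{equation}\label{traces}
b(\nu)=\sum_\rho W_\rho(\nu)\,\alpha_\rho(\Fr_\ell)^{\ord_\ell\nu}\prod_{q\notin S',\ q\neq\ell}\Tr\Sym^{\ord_q\nu}\rho(\Fr_q).
\end{equation}
Here $\rho$ runs over finitely many continuous representations $G\to\mathrm{GL}_2(\overline{\Q}_2)$, and the $W_\rho$ are locally constant on $\mathcal{A}$. If $\ell\neq1$, the restriction of $\rho$ to the decomposition group at $\ell$ is the sum of an unramified character $\alpha_\rho$ and a character of order $2$ on inertia. If $\ell=1$, the factor with $\alpha_\rho$ is omitted.
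\end{lem}

\begin{proof}
Let $B'$ be the totally definite quaternion algebra that differs from $\mathbb{B}$ only at $\fp$, and put $G'=B'^\times/k^\times$. Let $U'$ agree with $U$ outside $\fp$ and be the image of the units of the maximal order at $\fp$. The supersingular points of $X_U$ modulo $\fp$ form the set $G'(k)\backslash G'(\A_{k,f})/U'$, and they are rational over $\F_{\fp^2}$. Lift $\psi\circ f$ to an integer valued function $\tilde\psi$ on this set.

By \cite[\S3]{CV}, the cycle $Z(\xi)$ reduces to the orbit of $\A_{K_n,f}^\times$ through an element $h$. Here $h^{-1}\xi_1h=\xi$ outside $\fp$, for a pure quaternion $\xi_1\in B'$ of the same norm, which embeds $K_n$ in $B'$. For a $U'$-invariant Schwartz function $\phi$ on the pure quaternions, consider
\[\sum_{h\in G'(k)\backslash G'(\A_{k,f})/U'}\tilde\psi(h)\sum_{\xi_1\in B',\ \xi_1\text{ pure}}\phi(h^{-1}\xi_1h)\,\mathbf{q}^{\mathrm{Nrd}(\xi_1)/d\ell}.\]
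This is a combination of ternary theta series. At $S\cup\{\fp\}$, let $\phi$ select one $U'$-orbit for each norm in $d\ell\,\mathcal{U}$. At the rest of $S'$, let it select the integral vectors with such norms. Elsewhere let it select the integral vectors, primitive at $\ell$. By unfolding, the coefficients modulo $2^N$ are the $c(\nu)$.

Divide this series by $2^j$ and multiply it by $\sum_{x\in\cO_k}\mathbf{q}^{x^2}\equiv1\bmod2$. We obtain a Hilbert modular form $\sum b(\nu)\mathbf{q}^\nu$ of parallel weight $2$, with integer coefficients and maximal level outside $S'$ and $\ell$.

Suppose $\ell\neq1$, and let $L$ be the unimodular ternary lattice at $\ell$. For each isotropic line $x\subset L/\ell L$, let $L_x$ be its preimage. The characteristic function of the primitive vectors of norm divisible by $\ell$ is $\sum_x(1_{L_x}-1_{\ell L})$. For the form $\mathrm{Nrd}/\ell$, all these lattices have level $\ell$ and discriminant of odd valuation. So our form has level $\Gamma_0(\ell)$ at $\ell$, with the ramified quadratic character.

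Extend the form to an adelic form on $\mathrm{GL}_2$, shrinking the level at $S'$ if necessary, and decompose it into automorphic representations. At $\ell\neq1$, each is a principal series with one unramified character and one character of order $2$ on the units. Attach Galois representations to the cuspidal terms by \cite{Car} and \cite{Tay}, and sums of two characters to the Eisenstein terms. The factorization of Whittaker functions and local-global compatibility give \eqref{traces}.
\end{proof}

Let $\cG\subset\mathcal{A}\times G$ be the group of pairs $(a,\gamma)$ such that $\gamma$ acts on the maximal abelian extension unramified outside $S'$ and $\infty$ as the Artin symbol of $a^{-1}$. Both projections are surjective, since $\cO_S$ has narrow class number one. By Chebotarev's theorem, the pairs $(q,\Fr_q)$ are dense in $\cG$, where $q$ runs over the prime generators and $\Fr_q$ over its conjugacy class. The right side of \eqref{traces} is continuous in these pairs. So every identity between traces gives a congruence modulo $2$ between the $b(\nu)$ at sufficiently close primes.

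\begin{prop}\label{three}
Let $d\ell$ be a product of distinct primes, with $\ell$ prime and $\fp_0\nmid d\ell$. Suppose we are given either a prime $q\nmid d\ell$ with $dq\in\cN$, or a prime $q'\nmid d\ell$ with $d\ell q'\in\cN$. Then we can choose the other one of $q,q'$, and a prime $\tilde q'$, with the following properties. The elements $\ell q$, $q'$, $\tilde q'$ have the same square classes at $S$, at $\fp_0$ and at the primes of $d$. The product $q'\tilde q'$ is a nonsquare modulo $\ell$. Moreover:
\begin{enumerate}
\item $\kappa_m(d\ell q';q')=\kappa_m(d\ell\tilde q';\tilde q')$.
\item Suppose that some $S$-unit is a nonsquare modulo $q'$, and that $v(n)>m$ for all $n\in\cN$ having more prime factors than $d\ell$. Then
\[\kappa_{m+1}(d\ell q';q')+\kappa_{m+1}(d\ell\tilde q';\tilde q')=\kappa_m(dq;q).\]
\end{enumerate}
\end{prop}

\begin{proof}
All these classes lie in the finite group of allowed classes unramified outside $S$ and $d\ell$. Choose finitely many test primes for the given element of $\cN$, different from $\ell$, that separate this group. Include them in $S'$. It suffices to prove the identities at each of them.

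Let $\iota\in G$ lift a generator of tame inertia at $\ell$. Then $(1,\iota)$ and $(\ell,\Fr_\ell)$ lie in $\cG$. So we can find primes $q,\tilde q,q',\tilde q'$, one of them the given one, close to
\[(a,\gamma),\qquad(a,\gamma\iota),\qquad(a\ell,\gamma\Fr_\ell),\qquad(a\ell,\gamma\Fr_\ell\iota)\]
for some $(a,\gamma)\in\cG$. Since $\iota$ moves $\sqrt\ell$, reciprocity shows that $q\tilde q$ and $q'\tilde q'$ are nonsquares modulo $\ell$.

Lemma \ref{theta}, with $1$ in place of $\ell$, gives $\kappa_m(dq;q)=\kappa_m(d\tilde q;\tilde q)$, because the representations in that case are trivial on $\iota$. Now apply the lemma with $\ell$ and $\nu_0=a\ell$. The operator $1+\rho(\iota)$ is twice the projector onto $\alpha_\rho$. So
\[\Tr\rho(\gamma\Fr_\ell)+\Tr\rho(\gamma\Fr_\ell\iota)=\alpha_\rho(\Fr_\ell)\bigl(\Tr\rho(\gamma)+\Tr\rho(\gamma\iota)\bigr).\]
Hence, for every $j$ to which the lemma applies,
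\begin{equation}\label{edge}
b(q')+b(\tilde q')\equiv b(\ell q)+b(\ell\tilde q)\pmod2.
\end{equation}
The two terms on the left come from $y(d\ell q')$ and $y(d\ell\tilde q')$. By \eqref{norm}, those on the right come from $(a_\ell-1-\chi)y(dq)$ and $(a_\ell-1+\chi)y(d\tilde q)$, with $\chi=\pm1$.

The lemma always applies with $j=m$. The right side of \eqref{edge} is then even, and \eqref{test} gives (1).

Under the hypotheses of (2), it applies with $j=m+1$. Indeed, if $\ord_\ell\nu$ is odd, primitivity gives an even factor $u_e(\ell)$ with $e\geq1$. If $\ord_\ell\nu$ is even, reciprocity with the given $S$-unit shows that some prime outside $S'$ and $\ell$ divides $\nu$ to an odd power. Then the squarefree part of $d\ell\nu$ has more prime factors than $d\ell$. Exactly one of $(a_\ell-1\pm\chi)/2$ is odd, so \eqref{edge} gives (2).
\end{proof}

\subsection{End of the proof}
Call $n\in\cN$ \emph{minimal} if $v(n)=m$.

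\smallskip
\underline{Claim 1:} If $n$ is minimal, then $\kappa_m(n;q)=s$ for every prime $q\mid n$. In particular, $s$ is trivial at every prime factor of $n$.

Let $\ell\neq q$ be another prime factor of $n$. By Proposition \ref{three}(1), the localization of $\kappa_m(n;q)$ at $\ell$ lies in both Kummer images of type $I_0^*$. So it is zero. The class is therefore nonzero, allowed and unramified outside $S$, and \eqref{unique} applies.

\smallskip
\underline{Claim 2:} The number of prime factors of a minimal element is bounded.

Apply Lemma \ref{theta} with $d=\ell=1$, $\fp=\fp_0$, $S'=S\cup\{\fp_0\}$ and $j=m$. Modulo squares of $S$-units, finitely many neighbourhoods $\mathcal{U}$ cover $\cN$. Suppose $n$ has enough prime factors. Then we can write $n=n'q_1q_2q_3$ with the three pairs $(q_i,\Fr_{q_i})$ as close to each other as we like. For any $2\times2$ matrix,
\[(\Tr)^3+\Tr\Sym^3=2\Tr\cdot\Tr\Sym^2.\]
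So $b(n)+b(n'q_1^3)\equiv2b(n'q_1^2q_2)\equiv0\bmod2$. By \eqref{norm}, $b(n'q_1^3)$ is even, since here $u_0$ and $u_1$ are both odd. Hence $\kappa_m(n;q_1)$ vanishes at $\Fr_{\fp_0}$. By Claim 1, $n$ is not minimal.

\smallskip
\underline{Claim 3:} Every minimal element is prime.

Let $dq$ be minimal, with $q$ prime and with the largest possible number of prime factors. Suppose $d$ has a prime factor $\ell$. Consider the allowed classes that are unramified outside $S$ and $d$, and that satisfy the Kummer conditions of $A_{dq}$ at the primes of $d/\ell$. By Poitou--Tate duality, their localizations at $\ell$ form a space of dimension $2$. Choose such a class $c$ that is nonzero at $\ell$. Then $c\notin\{0,s\}$ by Claim 1.

Write $s=(s_1,s_2)$ and $c=(c_1,c_2)$. These are linear forms on an elementary abelian quotient of $G_k$, and $s_1,s_2$ are independent by hypothesis. By unique factorization, the quadratic form $s_1c_2+s_2c_1$ is nonzero. So there is a prime $p\nmid\fp_0dq$ such that the Weil pairing of $s(\Fr_p)$ and $c(\Fr_p)$ is nontrivial.

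Apply Proposition \ref{three} to $d$, $p$ and the given $q$. The new prime $q'$ has $s(\Fr_{q'})=s(\Fr_p)+s(\Fr_q)\neq0$, and the coordinates of $s$ are $S$-units. So part (2) applies, and gives
\[\kappa+\tilde\kappa=s,\qquad\kappa=\kappa_{m+1}(dpq';q'),\quad\tilde\kappa=\kappa_{m+1}(dp\tilde q';\tilde q').\]
At $p$, these classes lie in the two Kummer images \eqref{I0}, for $\varphi$ and for $\varphi+1$. It follows that the $\varpi$-component of $\kappa$ is $s(\Fr_p)$. So $\kappa$ and $c$ pair nontrivially at $p$. They pair trivially at all places other than $p$ and $\ell$. By reciprocity, $\kappa$ is nonzero at $\ell$.

Now apply Proposition \ref{three}(2) to $dp/\ell$, $\ell$ and the given $q'$. It expresses a class $\kappa_m(dpq''/\ell;q'')$ as the sum of $\kappa$ and a class lying in the other Kummer image of type $I_0^*$ at $\ell$. This sum is nonzero at $\ell$, so $dpq''/\ell$ is minimal. But $s$ is nontrivial at its prime factor $p$, which contradicts Claim 1.

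\smallskip
\underline{Claim 4:} $q_0$ is minimal.

Use Lemma \ref{theta} as in Claim 2. Let $\mathcal{C}\subset\cG$ be the preimage of the coset $q_0\mathcal{A}^2$. By \eqref{traces}, there is a locally constant function $\beta$ on $\mathcal{C}$ with $\beta(q,\Fr_q)=\kappa_m(q;q)(\Fr_{\fp_0})$ for all primes $q\in\cN$. For $2\times2$ matrices,
\[\Tr(gh^2)=\Tr(gh)\Tr(h)-\Tr(g)\Tr(h)^2+\Tr(g)\Tr\Sym^2(h).\]
Apply this to $g\in\mathcal{C}$ and $h\in\cG$. The first two terms on the right give coefficients at products of two and of three distinct primes. These are even by Claim 3. The last term gives a coefficient $b(qp^2)$, which is congruent to $\beta(g)$ by \eqref{norm}. So $\beta(gh^2)=\beta(g)$.

The closed subgroup of $\cG$ generated by squares maps onto $\mathcal{A}^2$. It contains all commutators, and these topologically generate $\ker(\cG\to\mathcal{A})$, because $\cG\to G$ is surjective. Hence $\beta$ is constant on $\mathcal{C}$. By Claims 1 and 3, it is nonzero at $n_*$. So it is nonzero at $q_0$.

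\smallskip
Thus $y(q_0)$ has infinite order, and Theorem \ref{converse} follows. \qed

\end{document}
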